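\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Sm}{{\mathbb S}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}

\title{On the convergence to a traveling wave\\ in thermo-diffusive and epidemic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For all Lewis numbers larger than $1/2$, we show that solutions to thermo-diffusive systems of the KPP type with localized initial conditions converge, uniformly in $\Rm^d$, to the minimal speed traveling wave with the Bramson-G\"artner logarithmic shift. This covers quadratic autocatalysis and the diffusive Kermack-McKendrick model. The location of the front is found for all Lewis numbers.
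\end{abstract}

\section{Introduction}

We study the long time behavior of the system
\begin{equation}\label{sys}
\begin{aligned}
u_t&=\nu\Delta u-ug(v),\\
v_t&=\kappa\Delta v+ug(v)-\gamma v,
\end{aligned}
\end{equation}
posed in $\Rm^d$, $d\ge1$, with $\nu,\kappa>0$ and $\gamma\ge0$. In combustion, $u$ is the fuel, $v$ is the temperature and $\gamma$ is the rate of heat loss. For a linear $g$, the system describes quadratic autocatalysis when $\gamma=0$. When $\gamma>0$, it is the Kermack-McKendrick (SIR) epidemic model in which both the susceptibles $u$ and the infectives $v$ diffuse.

The nonlinearity $g\in C^2([0,\infty))$ is assumed to satisfy
\begin{equation}\label{g-hyp}
g(0)=0,\qquad g'(0)>\gamma,\qquad g(v)\hbox{ is non-decreasing},\qquad g(v)/v\hbox{ is non-increasing}.
\end{equation}
We rescale space and time so that
\begin{equation}\label{normal}
\kappa=1,\qquad g'(0)-\gamma=1.
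\end{equation}
The Lewis number is then $1/\nu$. The initial conditions are bounded functions such that
\begin{equation}\label{data}
0\le u_0\le1,\qquad v_0\ge0,\qquad v_0\not\equiv0,\qquad 1-u_0\hbox{ and }v_0\hbox{ are compactly supported}.
\end{equation}
Their size is not restricted otherwise. Since $0<g(v)\le g'(0)v$ for $v>0$, the solution is global, and it is classical for $t>0$, with $0<u\le1$ and $v>0$.

In the units \eqref{normal}, the minimal speed of a traveling wave is $2$, and its profile solves
\begin{equation}\label{wave}
\nu U''+2U'=Ug(V),\qquad V''+2V'=\gamma V-Ug(V),\qquad (U,V)(+\infty)=(1,0).
\end{equation}
Let us set
\begin{equation}\label{m-def}
m(t)=2t-k\log(1+t),\qquad k=\frac{d+2}{2}.
\end{equation}
Our main result says that every solution converges to this wave.

\begin{theorem}\label{thm-main}
Assume \eqref{g-hyp}-\eqref{normal} and let $0<\nu<2$.

(i) The problem \eqref{wave} has a bounded positive solution, unique up to a translation. It can be normalized so that $V(y)=(y+O(1))e^{-y}$ as $y\to+\infty$. It has a limit $(U_-,V_-)$ as $y\to-\infty$. If $\gamma=0$, then $(U_-,V_-)=(0,1)$. If $\gamma>0$, then $V_-=0$ and $0<U_-<\gamma/g'(0)$.

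(ii) For any solution to \eqref{sys} with initial conditions as in \eqref{data}, there is a continuous function $s_\infty$ on the unit sphere $\Sm^{d-1}$ such that
\begin{equation}\label{conv}
\lim_{t\to+\infty}\ \sup_{x\ne0}\Big|(u,v)(t,x)-(U,V)\Big(|x|-m(t)-s_\infty\Big(\frac{x}{|x|}\Big)\Big)\Big|=0.
\end{equation}
\end{theorem}

For the epidemic model, it follows that the final density of susceptibles is the same number $U_-$ at every point, for every initial outbreak and in every dimension. The shift in \eqref{conv} is $s_\infty=\log\alpha$, with the function $\alpha$ given by the next theorem, in which the Lewis number is arbitrary.

\begin{theorem}\label{thm-edge}
Assume \eqref{g-hyp}-\eqref{data} and let $\nu>0$. The limit
\begin{equation}\label{alpha}
\alpha(\theta)=\frac1{(4\pi)^{d/2}}\lim_{t\to+\infty}\int_{\Rm^d}(x\cdot\theta-2t)e^{x\cdot\theta-2t}v(t,x)\,dx
\end{equation}
exists and is a positive continuous function of $\theta\in\Sm^{d-1}$. There is $C>0$ such that
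\begin{equation}\label{edge}
\big|e^{y}v(t,(m(t)+y)\theta)-\alpha(\theta)y\big|\le C,\quad\hbox{for all $t\ge4$, $0\le y\le t^{1/5}$ and $\theta\in\Sm^{d-1}$.}
\end{equation}
In addition, for each $0<\lambda<\min(1,2/\nu)$ we have
\begin{equation}\label{ahead}
v(t,x)+1-u(t,x)\le C_\lambda e^{-\lambda(|x|-m(t))},\quad\hbox{for all $t>0$ and $x\in\Rm^d$.}
\end{equation}
\end{theorem}

Thus, the front is located at $|x|=m(t)+O(1)$ for all $\nu>0$. We do not know whether its profile converges when $\nu\ge2$.

In the special case $\nu=1$, $\gamma=0$ and $u_0+v_0\equiv1$, the system reduces to the Fisher-KPP equation
\[
v_t=\Delta v+(1-v)g(v),
\]
for which \eqref{conv} is well known. In one dimension, convergence in shape goes back to Kolmogorov, Petrovskii and Piskunov~\cite{KPP}, and the logarithmic shift is due to Bramson~\cite{Bramson}; see \cite{HNRR,NRR} for PDE proofs. In $\Rm^d$, the front was located by G\"artner~\cite{Gartner}, and convergence with an angle-dependent shift was proved by Roquejoffre, Rossi and Roussier-Michon~\cite{RRR}. These results rely on the comparison principle, which \eqref{sys} does not have. When $\gamma>0$, the reduction to a single equation is lost even for equal diffusivities.

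Much less has been proved for the system. For quadratic autocatalysis, Billingham and Needham~\cite{BN} constructed the traveling waves. They predicted, from formal asymptotics and numerics, that compactly supported initial conditions select the slowest one. Focant and Gallay~\cite{FG} proved stability of the waves under small perturbations when $\nu$ is close to $1$. The closest result to ours is that of Chen and Qi~\cite{CQ}, who showed, for $d=1$, $g(v)=v$, $\gamma=0$ and $u_0\equiv1$, that the reaction takes place at
\[
|x|=2t-\frac32\log t+O(1).
\]
For $\gamma>0$, the waves were constructed by Hosono and Ilyas~\cite{HI}. Related problems in cylinders were studied in~\cite{BHKR}, and Ducrot~\cite{Ducrot} found the spreading speed for rapidly decaying initial conditions, which places the front at $2t+o(t)$. Convergence to a wave was obtained by Ducrot and Giletti~\cite{DG} for immobile susceptibles, when an integration in time leads to a single equation.

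There are also two general approaches to fronts without a comparison principle. Avery and Scheel~\cite{AS} and Avery~\cite{Avery} prove convergence with the logarithmic shift in one dimension, under spectral assumptions, for an open set of initial conditions close to a wave. Guo and Shimojo~\cite{GS} use a relative entropy to treat large perturbations of waves in predator-prey and epidemic systems with equal diffusivities. They need the initial weighted entropy to be finite, which rules out compactly supported~$v_0$. To our knowledge, \eqref{conv} was open both for autocatalysis with unequal diffusivities and for the SIR model with any $\nu>0$, already in one dimension.

One step in the proof of Theorem~\ref{thm-main} uses an idea of Leontev and Ryzhik~\cite{LR}. They proved a uniform bound on $v$ for $\gamma=0$ and a wide class of nonlinearities; see \cite{MP,LaRR} for earlier bounds and \cite{Wang} for an extension. They observed that species with different diffusivities can be compared after an additional averaging, and that the price of the comparison is paid by the reaction in the regions that are hot. We put this idea into a differential form, as a maximum principle for spatial averages. Applied to $2u+v$, with a hot-cold decomposition as in~\cite{LR}, it gives the bound on $v$ that is needed to locate the front. A test function argument for the relative entropy of two solutions, taken in the form used in~\cite{GS}, can be stated in the same terms: an average of the entropy is a subsolution to the linearized equation. This leads to a Liouville theorem, which replaces the comparison principle: a solution defined for all $t\in\Rm$ is determined by its leading edge. The leading edge is then found by linear arguments. That it should select the shift is the point of view of~\cite{NRR}, and the integral in \eqref{alpha} is an analog of the derivative martingale of Lalley and Sellke~\cite{LS}.

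The maximum principle for the averages is explained in Section~\ref{sec:aver}. In Section~\ref{sec:main}, we prove the Liouville theorem and deduce Theorem~\ref{thm-main} from Theorem~\ref{thm-edge}. The latter is proved in Section~\ref{sec:edge}, which does not use Section~\ref{sec:main}.

\section{A maximum principle for the averages}\label{sec:aver}

\subsection{The averaging kernel}

We write $G_a(t,x)=(4\pi at)^{-d/2}e^{-|x|^2/(4at)}$ for the heat kernel and $\cS_a(t)$ for the corresponding semi-group, and drop the subscript when $a=1$. The constants $C$ may depend on $d$, $\nu$, $\gamma$, $g$ and the solutions at hand, but not on time, position or direction. The second equation in \eqref{sys} has the form
\begin{equation}\label{b-def}
v_t=\Delta v+(1-b)v,\qquad b=g'(0)-u\,\frac{g(v)}{v}\in[0,1+\gamma].
\end{equation}
In particular, we have
\begin{equation}\label{two-sided}
e^{-\gamma\tau}\cS(\tau)v(t,\cdot)\le v(t+\tau,\cdot)\le e^{\tau}\cS(\tau)v(t,\cdot),\quad\hbox{for all $t,\tau\ge0$.}
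\end{equation}

Suppose that two non-negative functions satisfy
\[
(h_1+h_2)_t\le\nu\Delta h_1+\Delta h_2+F.
\]
If $\nu=1$, their sum obeys the maximum principle. Otherwise, there is an error $(\nu-1)\Delta h_1$. After a convolution with a positive kernel $K$, the function $Z=K*(h_1+h_2)$ satisfies
\begin{equation}\label{basic}
Z_t-\Delta Z\le(\nu-1)(\Delta K)*h_1+K*F.
\end{equation}
The error no longer contains derivatives of $h_1$, so a reaction term can absorb it. In~\cite{LR}, the averaging is done with the heat kernel, and the comparison of kernels used there is an integrated form of the inequality $\Delta G\ge-(d/2t)G$. We need to bound $\Delta K$ from both sides, and take instead
\begin{equation}\label{K-def}
K(x)=c_{\mu,R}\,e^{-\mu\phi(x)},\qquad\phi(x)=\sqrt{R^2+|x|^2},\qquad\int_{\Rm^d}K(x)\,dx=1,
\end{equation}
with parameters $\mu,R>0$. As $\Delta K/K=\mu^2|x|^2/\phi^2-\mu\Delta\phi$ and $0\le\Delta\phi\le d/\phi$, we have
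\begin{equation}\label{K-prop}
-\frac{\mu d}{R}K\le\Delta K\le\mu^2K\ \hbox{ in $\Rm^d$},\qquad\Delta K\ge0\ \hbox{ for }|x|\ge R_*:=\max\Big(R,\frac{2d}{\mu}\Big).
\end{equation}
We will also use the inequalities $G(1,\cdot)\le CK$ and $\cS(1)K\le CK$. The second one follows from $K(x+x')\le e^{\mu|x'|}K(x)$.

\subsection{A comparison with the linearized equation}

The following lemma is the reason for the restriction $\nu<2$. Its application will require a kernel that decays faster than the traveling wave, that is, $\mu>1$.

\begin{lemma}\label{lem-compare}
Let $0<\nu<2$. Choose $\mu>1$ so that $(\nu-1)\mu^2\le1$, and let $K$ be given by \eqref{K-def} with $R=\mu d$. Assume that $h_1,h_2\in C^{1,2}([s,T]\times\Rm^d)$ are non-negative, grow at most polynomially in $x$, and satisfy
\begin{equation}\label{h-ineq}
(h_1+h_2)_t\le\nu\Delta h_1+\Delta h_2+h_2.
\end{equation}
Then $Z=K*(h_1+h_2)$ obeys
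\begin{equation}\label{Z-compare}
Z(T,\cdot)\le e^{T-s}\cS(T-s)Z(s,\cdot).
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
We have $(\nu-1)\Delta K\le K$. This follows from the upper bound on $\Delta K$ in \eqref{K-prop} if $\nu\ge1$, and from the lower bound if $\nu<1$. Hence, for any $x_0\in\Rm^d$, the positive function
\[
\Phi(t,x)=e^{T-t}[\cS(T-t)K](x_0-x)
\]
satisfies
\[
\Phi_t+\Delta\Phi+\Phi=0,\qquad \Phi_t+\nu\Delta\Phi=(\nu-1)\Delta\Phi-\Phi\le0.
\]
It decays exponentially in $x$, together with its derivatives. We may therefore multiply \eqref{h-ineq} by $\Phi$ and a cut-off, integrate by parts and remove the cut-off. This gives
\[
\int_{\Rm^d}\Phi(h_1+h_2)\,dx\,\Big|_{t=s}^{t=T}\le\int_s^T\!\int_{\Rm^d}\big[(\Phi_t+\nu\Delta\Phi)h_1+(\Phi_t+\Delta\Phi+\Phi)h_2\big]dx\,dt\le0,
\]
which is \eqref{Z-compare} at the point $x_0$.~$\Box$

\subsection{The hot-cold decomposition}

The next bound is a special case of the theorem in~\cite{LR} when $\gamma=0$; see also~\cite{Ducrot} for $\gamma>0$. With \eqref{basic}, the hot-cold argument is short and covers both cases.

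\begin{lemma}\label{lem-bound}
For any $\nu>0$, there is $M>0$ such that $v(t,x)\le M$ for all $t>0$ and $x\in\Rm^d$.
\end{lemma}

\noindent{\bf Proof.}
If $\nu\ge1$, we follow Martin and Pierre~\cite{MP}. Since $G\le\nu^{d/2}G_\nu$ and $u\ge0$, the Duhamel formulas for $v$ and $u$ give
\[
v(t,\cdot)\le\|v_0\|_{L^\infty}+\nu^{d/2}\int_0^t\cS_\nu(t-s)[ug(v)](s,\cdot)\,ds\le\|v_0\|_{L^\infty}+\nu^{d/2}.
\]

Let now $\nu<1$. We take $\mu=1$ and $R=2d/g(1)$ in \eqref{K-def}, so that $-2\Delta K\le g(1)K$, and set $Z=K*(2u+v)$. As in \eqref{basic}, we have
\begin{equation}\label{Z-hot}
(Z_t-\Delta Z)(t,x)\le\int_{\Rm^d}\big[-2(1-\nu)\Delta K(x-x')-K(x-x')g(v(t,x'))\big]u(t,x')\,dx'.
\end{equation}
Call a point $(t,x)$ hot if $v(t,\cdot)\ge1$ in $B_{R_*}(x)$, and cold otherwise. At a hot point, the bracket in \eqref{Z-hot} is non-positive inside this ball by the choice of $R$, and outside of it by \eqref{K-prop}. Thus, $Z_t\le\Delta Z$ at all hot points.

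Fix $T>1$ and let $N$ be the supremum of $v$ over $(0,T]\times\Rm^d$, which is finite by \eqref{two-sided}. If $(t,x)$ is cold and $1\le t\le T$, then $v(t,x')<1$ for some $x'\in B_{R_*}(x)$. The lower bound in \eqref{two-sided} shows that, for any $\rho>0$, the integral of $v(t-1,\cdot)$ over $B_\rho(x)$ is bounded by a constant $C_\rho$. The upper bound in \eqref{two-sided} then gives
\[
Z(t,x)\le2+C[K*v(t-1,\cdot)](x)\le C_\rho'+CN\int_{|x'|>\rho}K(x')\,dx'.
\]
Hence, for every $\eps>0$ there is $C_\eps$, independent of $T$, such that $Z\le C_\eps+\eps N$ at all cold points with $t\le T$, and also everywhere for $t\le1$. The bounded function $Z$ is a subsolution to the heat equation wherever it exceeds this level. By the maximum principle, $Z\le C_\eps+\eps N$ in all of $(0,T]\times\Rm^d$.

Finally, \eqref{two-sided} and $G(1,\cdot)\le CK$ imply that $v(t,\cdot)\le CZ(t-1,\cdot)$ for $t\ge1$. Therefore, $N\le C(1+C_\eps+\eps N)$, with $C$ independent of $\eps$ and $T$. Taking $\eps=1/(2C)$ finishes the proof.~$\Box$

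\medskip
Since $g\in C^2$, it follows from Lemma~\ref{lem-bound} that the coefficient $b$ in \eqref{b-def} satisfies
\begin{equation}\label{b-bound}
0\le b=\Big(g'(0)-\frac{g(v)}v\Big)+(1-u)\frac{g(v)}v\le C(v+1-u).
\end{equation}

\section{The proof of Theorem~\ref{thm-main}}\label{sec:main}

In this section, we assume that $0<\nu<2$ and take Theorem~\ref{thm-edge} for granted.

\subsection{A Liouville theorem}

Let $H(p)=p-1-\log p$. This function is non-negative, decreases on $(0,1]$ and increases on $[1,\infty)$. Given two positive solutions $(u,v)$ and $(\tilde u,\tilde v)$ to \eqref{sys}, we introduce the relative entropies
\begin{equation}\label{h-def}
h_1=\tilde u\,H(u/\tilde u),\qquad h_2=\tilde v\,H(v/\tilde v).
\end{equation}
The following computation is in the spirit of~\cite{GS}. Note that neither solution has to be a traveling wave.

\begin{lemma}\label{lem-entropy}
If $\tilde u\le1$, then the functions \eqref{h-def} satisfy \eqref{h-ineq}.
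\end{lemma}

\noindent{\bf Proof.}
Set
\[
p=\frac u{\tilde u},\qquad q=\frac v{\tilde v},\qquad r=\frac{g(v)}{g(\tilde v)},\qquad f=\tilde ug(\tilde v),
\]
so that $ug(v)=fpr$. The function $(u,\tilde u)\mapsto\tilde uH(u/\tilde u)$ is jointly convex, and its partial derivatives are $1-1/p$ and $-\log p$. Therefore,
\[
(\partial_t-\nu\Delta)h_1\le-\Big(1-\frac1p\Big)fpr+f\log p=f\big[r-pr+\log p\big].
\]
In the same way,
\[
(\partial_t-\Delta)h_2\le\Big(1-\frac1q\Big)(fpr-\gamma v)-(f-\gamma\tilde v)\log q=f\Big[pr-\frac{pr}q-\log q\Big]-\gamma h_2.
\]
The terms $fpr$ cancel in the sum, and we obtain
\[
(h_1+h_2)_t-\nu\Delta h_1-\Delta h_2\le f\Big[H(r)-H\Big(\frac{pr}{q}\Big)\Big]-\gamma h_2\le fH(r)-\gamma h_2.
\]
By \eqref{g-hyp}, the number $r$ lies between $1$ and $q$, so that $H(r)\le H(q)$. We also have $f\le g'(0)\tilde v$. Thus, the right side is at most $(g'(0)-\gamma)h_2=h_2$.~$\Box$

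\medskip
Let $\cE$ be the set of bounded classical solutions to \eqref{sys} on $\Rm\times\Rm^d$, with $0\le u\le1$ and $v\ge0$, for which there is a constant $C$ such that
\begin{equation}\label{class}
|e^yv(t,x)-y|\le C,\qquad1-u(t,x)\le Ce^{-3y/4},\qquad\hbox{whenever }y:=x_1-2t\ge0.
\end{equation}

\begin{proposition}\label{prop-liouville}
The set $\cE$ has at most one element.
\end{proposition}

\noindent{\bf Proof.}
Take $(u,v)$ and $(\tilde u,\tilde v)$ in $\cE$. There is $y_0\ge1$ such that
\begin{equation}\label{y0}
u,\tilde u\ge\frac12,\qquad v,\tilde v\ge\frac12ye^{-y},\qquad\hbox{for }y\ge y_0.
\end{equation}
We also have $u(t,\cdot)\ge c\,\cS_\nu(1)u(t-1,\cdot)$ and $v(t,\cdot)\ge c\,\cS(1)v(t-1,\cdot)$ with some $c>0$, and similarly for $(\tilde u,\tilde v)$. Using \eqref{y0} in the slab $y_0\le y\le y_0+1$ at the time $t-1$, we see that all four functions are bounded from below by $e^{-C(1+y^2)}$ for $y\le y_0$. Hence, the entropies \eqref{h-def} are well defined, and
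\[
h_1+h_2\le C(1+y^2),\qquad\hbox{for }y\le y_0.
\]
For $y\ge y_0$, the inequality $H(p)\le(p-1)^2/p$, together with \eqref{class} and \eqref{y0}, gives
\[
h_1\le\frac{(u-\tilde u)^2}{u}\le Ce^{-3y/2},\qquad h_2\le\frac{(v-\tilde v)^2}{v}\le\frac{Ce^{-y}}{y}.
\]
Altogether, $h_1+h_2\le Ce^{-y}/(1+|y|)$ on $\Rm\times\Rm^d$.

Let $K$ be the kernel of Lemma~\ref{lem-compare} and $Z=K*(h_1+h_2)$. Then
\[
Z(t,x)\le e^{-y}\omega(y),\qquad\omega(y)=C\int_{\Rm^d}\frac{K(x')e^{x_1'}}{1+|y-x_1'|}\,dx'.
\]
Because $\mu>1$, the function $\omega$ is bounded and tends to zero as $y\to\pm\infty$. We now apply Lemmas~\ref{lem-entropy} and~\ref{lem-compare} on a time interval $[t-\tau,t]$. Multiplication by $e^y$ turns the equation $Z_t=\Delta Z+Z$ into the heat equation in the moving frame, so we get
\[
Z(t,x)\le\frac{e^{-y}}{\sqrt{4\pi\tau}}\int_\Rm e^{-(y-y')^2/(4\tau)}\omega(y')\,dy',\qquad\hbox{for all }\tau>0.
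\]
The right side tends to zero as $\tau\to+\infty$. Thus, $Z\equiv0$, which means that $u=\tilde u$ and $v=\tilde v$.~$\Box$

\subsection{Convergence near the front}

Let $(u,v)$ solve \eqref{sys} with initial conditions as in \eqref{data}, and set $s_\infty=\log\alpha$. Take any sequences $t_n\to+\infty$ and $\theta_n\to\theta$ in $\Sm^{d-1}$. After a rotation, we may assume that $\theta=e_1$. By Lemma~\ref{lem-bound} and parabolic regularity, the translates
\[
(u,v)(t_n+t,x_n+x),\qquad x_n=(m(t_n)+s_\infty(\theta_n))\theta_n,
\]
converge locally uniformly, along a subsequence, to a bounded classical solution $(\bar u,\bar v)$ on $\Rm\times\Rm^d$. For $t$ and $x$ fixed, and $y=x_1-2t$, we have
\[
|x_n+x|-m(t_n+t)\to y+s_\infty(\theta),\qquad\frac{x_n+x}{|x_n+x|}\to\theta.
\]
As $\alpha$ is continuous, \eqref{edge} gives in the limit
\[
\alpha(\theta)\big|e^y\bar v(t,x)-y-s_\infty(\theta)\big|\le C,\qquad\hbox{for }y>-s_\infty(\theta).
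\]
Together with the boundedness of $\bar v$ and \eqref{ahead} with $\lambda=3/4$, this shows that $(\bar u,\bar v)\in\cE$.

By Proposition~\ref{prop-liouville}, the set $\cE$ consists of exactly one element. Any space-time translation that preserves $x_1-2t$ maps $\cE$ into itself, and so leaves this element unchanged. It therefore has the form $(U,V)(x_1-2t)$, where $(U,V)$ is a bounded positive solution to \eqref{wave} with $V(y)=(y+O(1))e^{-y}$ as $y\to+\infty$. Since the limit is the same for all sequences $t_n$ and $\theta_n$, we have proved that
\begin{equation}\label{local}
(u,v)\big(t,(m(t)+s_\infty(\theta)+y)\theta\big)\to(U,V)(y),\qquad\hbox{as }t\to+\infty,
\end{equation}
uniformly in $\theta\in\Sm^{d-1}$ and locally uniformly in $y\in\Rm$.

\subsection{The properties of the wave}

We now complete the proof of part (i). Let $(U,V)$ be any bounded positive solution to \eqref{wave}. Its first and second derivatives are bounded as well, and the first equation gives
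\begin{equation}\label{Uprime}
U'(y)=\frac1\nu\int_{-\infty}^ye^{-2(y-y')/\nu}U(y')g(V(y'))\,dy'>0.
\end{equation}
In particular, $U<1$. The second equation reads $V''+2V'+(1-b)V=0$, with $b>0$ defined as in \eqref{b-def}, and $b(+\infty)=0$. By the Harnack inequality, the functions $V(y_n+\cdot)/V(y_n)$ are pre-compact in $C^1_{loc}$. If $y_n\to+\infty$, any limit is a positive solution to $f''+2f'+f=0$ on $\Rm$ with $f(0)=1$, and so equals $e^{-y}$. Hence, $V'/V\to-1$ at $+\infty$, and $V\le Ce^{-3y/4}$ on $\Rm$. By \eqref{Uprime} and \eqref{b-bound}, the same bound holds for $1-U$ and $b$. The function $(e^yV)''=be^yV$ is thus positive and decays exponentially at $+\infty$, while $(e^yV)'$ vanishes at $-\infty$. It follows that $e^yV=Ay+O(1)$ as $y\to+\infty$, with $A>0$. Therefore, a translate of the wave belongs to $\cE$, and this proves uniqueness.

By \eqref{Uprime}, the limit $U_-$ exists. Integrating the first equation in \eqref{wave}, we obtain
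\begin{equation}\label{U-int}
\nu U'(y)+2(U(y)-U_-)=\int_{-\infty}^yUg(V)\,dy',\qquad\int_\Rm Ug(V)\,dy'=2(1-U_-).
\end{equation}
If $\gamma=0$, then $V'<0$, as in \eqref{Uprime}. Thus, $V_->0$, and \eqref{U-int} forces $U_-=0$. An integration of the second equation then gives $V_-=1$.

If $\gamma>0$, the second equation and \eqref{U-int} show that $V$ is integrable, so that $V$ and $V'$ vanish at $-\infty$. Since $U$ is increasing, the first identity in \eqref{U-int} gives $2(U(y)-U_-)\le U(y)$ for very negative $y$. Hence, $U_->0$. Suppose that $g'(0)U_-\ge\gamma$. Then $\gamma V-Ug(V)\le CV^2$, and
\[
V'(y)+2V(y)\le C\int_{-\infty}^yV^2\,dy'.
\]
Given $y_1$, let $y$ be a point where $V$ attains its maximum over $(-\infty,y_1]$. As $V'(y)\ge0$, we get $2\le C\int_{-\infty}^{y_1}V\,dy'$, which fails as $y_1\to-\infty$. Thus, $g'(0)U_-<\gamma$, and part (i) is proved.

\subsection{Convergence behind the front}

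The region near the front is covered by \eqref{local}, and the region far ahead of it by \eqref{ahead}. To obtain \eqref{conv}, it remains to show that
\begin{equation}\label{wake}
\lim_{L\to+\infty}\ \limsup_{t\to+\infty}\ \sup_{|x|\le m(t)-L}\big(|u(t,x)-U_-|+|v(t,x)-V_-|\big)=0.
\end{equation}
We work in the domains
\[
\Omega(L,T)=\{(t,x):\ t>T,\ |x|<m(t)-L\},
\]
with $T$ so large that $m(T)>L$ and $1\le m'(t)\le2$ for $t\ge T$. Given $\eps>0$, we know from \eqref{local} that if $L$ is large, and $T$ is large depending on $L$, then
\begin{equation}\label{lateral}
|u-U_-|+|v-V_-|\le\eps\quad\hbox{on the lateral boundary of $\Omega(L,T)$.}
\end{equation}
Suppose that a function $f$, continuous up to the boundary, satisfies $f_t\le a\Delta f$ in $\Omega(L,T)$ with some $a>0$, and $f\le\Lambda$ on the lateral boundary. A comparison with $\Lambda+CG_a(t-T+1,x)$, for $C$ large, gives
\begin{equation}\label{forget}
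\limsup_{t\to+\infty}\ \sup_{|x|\le m(t)-L}f(t,x)\le\Lambda.
\end{equation}

If $\gamma=0$, we apply \eqref{forget} to $f=-v$ and find that $v\ge1/2$ in some domain $\Omega_0=\Omega(L_0,T_0)$. We then set $w=u$. If $\gamma>0$, we apply it to $f=u$ and find that $g'(0)u-\gamma$ is bounded from above by a negative constant in some such domain $\Omega_0$. We then set $w=v$. In both cases, there are $a\in\{\nu,1\}$ and $\beta>0$ such that
\begin{equation}\label{w-eq}
w_t\le a\Delta w-\beta w,\qquad ug(v)+\gamma v\le Cw,\qquad\hbox{in }\Omega_0.
\end{equation}
For $\lambda>0$, the function $\zeta=\exp\big(\lambda(\sqrt{1+|x|^2}-m(t))\big)$ satisfies
\[
-2\lambda\zeta\le\zeta_t\le-\lambda\zeta,\qquad0\le\Delta\zeta\le(\lambda^2+d\lambda)\zeta,\qquad\hbox{in }\Omega_0.
\]
It is bounded from below by a positive constant on the parabolic boundary of $\Omega_0$, and it is a supersolution for the first inequality in \eqref{w-eq} if $\lambda$ is small. Hence, $w\le C\zeta$, and both reaction terms in \eqref{sys} are bounded in absolute value by $C\zeta$ in $\Omega_0$.

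It follows that, for $C_0$ large, the four functions
\[
\pm(u-U_-)+C_0\zeta,\qquad\pm(v-V_-)+C_0\zeta
\]
are subsolutions in $\Omega_0$ to the heat equations with the diffusivities $\nu$ and $1$, respectively. By \eqref{lateral}, they are at most $\eps+C_0e^{\lambda(1-L)}$ on the lateral boundary of $\Omega(L,T)\subset\Omega_0$. The constants $C_0$ and $\lambda$ do not depend on $\eps$ or $L$, so \eqref{forget} gives \eqref{wake}. This completes the proof of Theorem~\ref{thm-main}.~$\Box$

\section{The proof of Theorem~\ref{thm-edge}}\label{sec:edge}

From now on, $\nu>0$ is arbitrary. We use the notation
\[
Y=|x|-m(t),\qquad\ell(t)=\log(3+t),\qquad\delta=\frac1{4+\nu}.
\]
We will first prove an upper bound on $v$ that is off by the factor $\ell(t)$. It is good enough to show that the limit \eqref{alpha} exists, and this will allow us to remove the logarithm.

\subsection{The absorption ahead of the front}

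\begin{lemma}\label{lem-absorb}
Let $A(t)\ge1$ be a non-decreasing function such that
\begin{equation}\label{A-hyp}
v(t,x)\le CA(t)(1+Y_+)^2e^{-Y},\quad\hbox{for all $t>0$ and $x\in\Rm^d$.}
\end{equation}
Then $v+1-u\le C_\lambda A(t)e^{-\lambda Y}$ for all $0<\lambda<\min(1,2/\nu)$, and
\begin{equation}\label{absorb}
b\le CA(t)e^{-2\delta Y},\qquad bv\le CA(t)^2e^{-Y-\delta|Y|}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
By \eqref{A-hyp} and Lemma~\ref{lem-bound}, we have $v\le C_\lambda A(t)e^{-\lambda Y}$ for all $\lambda\in(0,1)$. Thus, for any $\theta\in\Sm^{d-1}$,
\[
(\partial_t-\nu\Delta)(1-u)\le C_\lambda A(t)e^{-\lambda(x\cdot\theta-m(t))},\qquad1-u_0\le Ce^{-\lambda x\cdot\theta}.
\]
If $\nu\lambda<2$, we pick $c\in(\nu\lambda,2)$ and note that $m(t)-m(s)\ge c(t-s)-C_c$ for all $0\le s\le t$. The semi-group $\cS_\nu(\tau)$ multiplies $e^{-\lambda x\cdot\theta}$ by $e^{\nu\lambda^2\tau}$, so the Duhamel formula gives
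\[
e^{\lambda(x\cdot\theta-m(t))}(1-u(t,x))\le C_\lambda+C_\lambda A(t)\int_0^te^{-\lambda(c-\nu\lambda)(t-s)}ds\le C_\lambda A(t).
\]
Taking $\theta=x/|x|$ proves the first claim. The bound on $b$ follows from \eqref{b-bound} and the choice $\lambda=2\delta$. To bound $bv$, we combine it with $v\le CA(t)e^{-(1-\delta)Y}$ for $Y\ge0$, and use $bv\le C$ for $Y<0$.~$\Box$

\subsection{A reflection formula}

Fix $\theta\in\Sm^{d-1}$ and choose the coordinates $\xi=(\xi_1,\xi')$ so that $\theta=e_1$. All estimates below are uniform in $\theta$. By \eqref{b-def}, the function
\[
z(t,\xi)=e^{\xi_1}v(t,x),\qquad x=\xi+2t\theta,
\]
satisfies
\begin{equation}\label{z-eq}
z_t=\Delta z-bz,\qquad0\le z(t,\cdot)\le\cS(t)z(0,\cdot).
\end{equation}
Since $z(0,\cdot)$ is bounded and compactly supported, we have, for all $t\ge1$ and $n\ge1$,
\begin{equation}\label{tails}
\int_{\Rm^d}(1+|\xi|)z\,d\xi\le C\sqrt t,\qquad\int_{|\xi|>\sqrt t\,\ell(t)}(1+|\xi|)z\,d\xi\le C_nt^{-n}.
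\end{equation}

Given $T>0$ and $y\ge0$, we set $\eta=\xi_1+k\log(1+T)$ and introduce the kernel
\[
P(\tau,\xi)=G\big(\tau,(y-\eta,\xi')\big)-G\big(\tau,(y+\eta,\xi')\big)=\frac{2}{(4\pi\tau)^{d/2}}\,e^{-(y^2+\eta^2+|\xi'|^2)/(4\tau)}\sinh\frac{y\eta}{2\tau}.
\]
It is odd in $\eta$, non-negative for $\eta>0$, and satisfies
\begin{equation}\label{P-prop}
|P(\tau,\xi)|\le\frac{y|\eta|}{(4\pi)^{d/2}\tau^{k}},\qquad\int_0^\infty\!\int_{\Rm^{d-1}}|P(\tau,\xi)|\,d\xi'd\tau=\min(y,|\eta|).
\end{equation}
The inequality holds because $P=G(\tau,(y-\eta,\xi'))(1-e^{-y\eta/\tau})$, and the identity is the formula for the Green function of a half-line.

We write the Duhamel formula for \eqref{z-eq} on a time interval $[s,T]$ at the two points with $\eta=\pm y$ and $\xi'=0$. Subtracting the results and multiplying by $(1+T)^k$, we obtain
\[
e^yv(T,(m(T)+y)\theta)-e^{-y}v(T,(m(T)-y)\theta)=J_0(s)-J_+(s)+J_-(s),
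\]
where
\[
\begin{aligned}
J_0(s)&=(1+T)^k\int_{\Rm^d}P(T-s,\xi)z(s,\xi)\,d\xi,\\
J_\pm(s)&=(1+T)^k\int_s^T\!\int_{\pm\eta>0}|P(T-t,\xi)|\,bz\,d\xi\,dt\ge0.
\end{aligned}
\]
By Lemma~\ref{lem-bound}, the second term on the left side is bounded, and $(1+T)^kbz=e^\eta bv\le Ce^\eta$. Hence, \eqref{P-prop} gives $J_-(s)\le C\int_{-\infty}^0|\eta|e^\eta d\eta\le C$. We conclude that
\begin{equation}\label{reflect}
\big|e^yv(T,(m(T)+y)\theta)-J_0(s)+J_+(s)\big|\le C,\quad\hbox{for all $0\le s<T$ and $y\ge0$.}
\end{equation}

Let us first take $s=0$. For $T\ge1$, we have $J_0(0)\le Cy\,\ell(T)$ by \eqref{P-prop}. Dropping the term $J_+(0)\ge0$ leads to
\begin{equation}\label{rough}
v(t,x)\le C\ell(t)(1+Y_+)e^{-Y},
\end{equation}
for $t\ge1$ and $Y\ge0$. This bound also holds for $Y<0$ by Lemma~\ref{lem-bound}, and for $t\le1$ by \eqref{two-sided}. Thus, Lemma~\ref{lem-absorb} applies with $A(t)=\ell(t)$.

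\subsection{The first moment}

The integral in \eqref{alpha} is $I(t)=\int\xi_1z(t,\xi)\,d\xi$. Let $t\ge1$ and set
\[
\sigma=x\cdot\theta-m(t)=\xi_1+k\log(1+t),
\]
so that $\sigma\le Y$ and $z=(1+t)^{-k}e^\sigma v$. The function $(1+Y_+)e^{-Y}$ is non-increasing, so \eqref{rough} implies that $z\le Ct^{-k}\ell(t)(1+\sigma_+)$. Lemma~\ref{lem-bound} also gives $\sigma_-z\le Ct^{-k}$. We integrate these bounds over the ball $|\xi|\le\sqrt t\,\ell(t)$ and use \eqref{tails} outside of it. As $(\xi_1)_-\le\sigma_-+k\ell(t)$, this yields
\begin{equation}\label{mass}
\int_{\Rm^d}z\,d\xi\le\frac{C\ell(t)^{d+2}}{\sqrt t},\qquad\int_{\Rm^d}(\xi_1)_-z\,d\xi\le\frac{C\ell(t)^{d+3}}{\sqrt t}.
\end{equation}

Next, \eqref{absorb} with $A=\ell$ shows that
\[
bz\le Ct^{-k}\ell(t)^2e^{-(|x|-x\cdot\theta)}e^{-\delta|Y|}.
\]
We have $|\xi_1|\le k\ell(t)+|Y|+(|x|-x\cdot\theta)$, and the integral of $e^{-(|x|-x\cdot\theta)/2}$ over the sphere $|x|=\rho$ is at most $C(1+\rho)^{(d-1)/2}$. Therefore,
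\begin{equation}\label{source}
\int_{\Rm^d}(1+|\xi_1|)\,bz\,d\xi\le\frac{C\ell(t)^3}{t^k}\int_0^\infty(1+\rho)^{(d-1)/2}e^{-\delta|\rho-m(t)|/2}d\rho\le\frac{C\ell(t)^3}{t^{3/2}}.
\end{equation}
Since $I'(t)=-\int\xi_1bz\,d\xi$, the limit in \eqref{alpha} exists, and
\begin{equation}\label{I-rate}
\big|I(t)-(4\pi)^{d/2}\alpha(\theta)\big|\le\frac{C\ell(t)^3}{\sqrt t}.
\end{equation}
For each $t$, the integral $I(t)$ is continuous in $\theta$. The convergence is uniform, so $\alpha$ is continuous as well.

To see that $\alpha$ is positive, we note that, by \eqref{absorb},
\[
b\le C\ell(t)e^{-2\delta\sigma}=C\ell(t)(1+t)^{-2\delta k}e^{-2\delta\xi_1}\le C_1e^{-2\delta\xi_1}.
\]
Let $\psi(\xi_1)$ solve
\[
\psi''=C_1e^{-2\delta\xi_1}\psi\ \hbox{ for }\xi_1>0,\qquad\psi(0)=0,\qquad\psi'(0)=1.
\]
This function is positive and convex, so that $\psi\le\xi_1\psi'$. The Gronwall inequality then shows that $\psi'$ is bounded, and $\psi\le C\xi_1$. By \eqref{z-eq}, we have
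\[
\frac d{dt}\int_{\xi_1>0}\psi z\,d\xi=\int_{\xi_1>0}(\psi''-b\psi)z\,d\xi+\int_{\xi_1=0}z\,d\xi'\ge0.
\]
As $z(1,\cdot)>0$, the integral of $(\xi_1)_+z$ stays above a positive constant for $t\ge1$. The integral of $(\xi_1)_-z$ tends to zero by \eqref{mass}. Hence, $\alpha(\theta)>0$.

\subsection{Removing the logarithm}

We return to \eqref{reflect}, this time with
\[
T\ge4,\qquad s=\sqrt T,\qquad0\le y\le T^{1/5}.
\]
In the ball $|\xi|\le T^{1/4}\ell(T)$, the explicit formula for $P$ gives
\[
(1+T)^kP(T-s,\xi)=\frac{y\eta}{(4\pi)^{d/2}}\Big(1+O\big(T^{-1/2}\ell(T)^2\big)\Big).
\]
Outside of this ball, we use \eqref{P-prop} and the second bound in \eqref{tails}. The first bound in \eqref{tails} shows that $\int|\eta|z(s,\xi)\,d\xi\le CT^{1/4}\ell(T)$. It follows that
\[
J_0(s)=\frac{y}{(4\pi)^{d/2}}\Big[I(s)+k\log(1+T)\int_{\Rm^d}z(s,\xi)\,d\xi\Big]+O\big(yT^{-1/4}\ell(T)^3\big).
\]
Using \eqref{mass} and \eqref{I-rate}, we arrive at
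\begin{equation}\label{J0}
|J_0(s)-\alpha(\theta)y|\le CyT^{-1/4}\ell(T)^{d+3}\le C.
\end{equation}

As $J_+(s)\ge0$, we deduce from \eqref{reflect} and \eqref{J0} that $v\le C(1+Y)e^{-Y}$ for $t\ge4$ and $0\le Y\le t^{1/5}$. If $Y\ge t^{1/5}$ or $t\le4$, then $\ell(t)\le C(1+Y_+)$ and we use \eqref{rough}, while for $Y<0$ we use Lemma~\ref{lem-bound}. Thus, \eqref{A-hyp} holds with $A\equiv1$. Lemma~\ref{lem-absorb} now gives \eqref{ahead}, as well as
\begin{equation}\label{sharp-abs}
bv\le Ce^{-(1+\delta)Y}.
\end{equation}

It remains to bound $J_+(s)$. For $s\le t\le T/2$, we have $(1+T)^k|P(T-t,\xi)|\le Cy\,\ell(T)(1+|\xi_1|)$ by \eqref{P-prop}. According to \eqref{source}, these times contribute at most
\[
Cy\,\ell(T)\int_{\sqrt T}^{T/2}\frac{\ell(t)^3}{t^{3/2}}\,dt\le CyT^{-1/4}\ell(T)^4\le C.
\]
For $T/2\le t\le T$, we have $Y\ge\sigma\ge\eta-k\log2$, so \eqref{sharp-abs} gives
\[
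(1+T)^kbz=e^\eta bv\le Ce^{-\delta\eta}.
\]
By the identity in \eqref{P-prop}, these times contribute at most $C\int_0^\infty\eta e^{-\delta\eta}d\eta$. Hence, $J_+(s)\le C$. Inserting this bound and \eqref{J0} into \eqref{reflect} proves \eqref{edge} and completes the proof of Theorem~\ref{thm-edge}.~$\Box$

\end{document}
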